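\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Modified Scattering of Large, Axisymmetric, Collisionless Plasmas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the multispecies Vlasov-Poisson system with large initial data. The existing theory of its large time behavior assumes that the electric field decays faster than $t^{-5/3}$. We dispense with this assumption for all axisymmetric, compactly supported data, whatever their size, the signs of the charges, or the angular momenta of the particles. At distance at least $\delta t$ from the axis, for any $\delta>0$, the field and the densities decay at the dispersive rates and have self-similar profiles. The distribution functions scatter along logarithmically modified characteristics, uniformly for velocities away from the axis. No mass is left on the axis, so modified scattering holds in $L^1$ on the whole phase space. We also show that the field of a neutral plasma can decay exponentially once the data need not have compact support.
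\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We study a plasma in which collisions are negligible and the particles interact only through the electric field that they create. There are $N$ species. A particle of species $\alpha$ has charge $q_\alpha\in\R$ and mass $m_\alpha>0$, and we write $e_\alpha=q_\alpha/m_\alpha$. The phase space densities $f^\alpha(t,x,v)\geq0$, with $x,v\in\R^3$, solve the Vlasov-Poisson system
\begin{equation}
\tag{VP}\label{VP}
\left\{\begin{aligned}
&\partial_tf^\alpha+v\cdot\nabla_xf^\alpha+e_\alpha E\cdot\nabla_vf^\alpha=0,\qquad \alpha=1,\dots,N,\\
&\rho=\sum_{\alpha=1}^Nq_\alpha\rho^\alpha,\qquad \rho^\alpha(t,x)=\int f^\alpha(t,x,v)\,dv,\\
&E=\Gamma*\rho,\qquad \Gamma(x)=\frac{x}{4\pi|x|^3},
\end{aligned}\right.
\end{equation}
with $f^\alpha(0)=f^\alpha_0$. The net charge $\cM=\int\rho\,dx$ is conserved, and the plasma is called neutral if $\cM=0$.

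Nonnegative data in $C^1_c(\R^6)$ launch a unique global $C^1$ solution, whose support is bounded on bounded time intervals \cite{LP,Pfaf,Sch91}; see also \cite{Glassey}. A central question is whether such a solution disperses as free particles do, so that $E$ and $\rho$ decay like $t^{-2}$ and $t^{-3}$, and whether it scatters. The answer is affirmative for small data \cite{BD,CK,IPWW}, and solutions of this kind can also be constructed from their limits at infinity \cite{FOPW}. To our knowledge, the only class of large initial data for which the question has been settled consists of spherically symmetric plasmas whose charges have one sign \cite{Horst90,Pan21}. In that case the force points outward everywhere. This property is lost if the symmetry is weakened or if both ions and electrons are present. In particular, it is lost for every neutral plasma.

For this reason Pankavich \cite{Pan22}, and then Mattingly, Pankavich, and Ben-Artzi \cite{MPB}, described the asymptotic behavior of \eqref{VP} under a hypothesis on the solution itself:
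\begin{equation}
\tag{A}\label{A}
\|E(t)\|_\infty\leq C(1+t)^{-p}\quad\text{for some }p>\tfrac53.
\end{equation}
The known a priori estimates are far weaker than \eqref{A}. Our purpose is to prove sharp decay and scattering without this hypothesis, for every plasma that has an axis of symmetry.

\medskip
\textbf{Organization of the paper.}
The remainder of Section \ref{sec:intro} recalls earlier work, states the results, and outlines the argument. Section \ref{sec:lemmas} contains the estimates on the field, the densities, and the characteristics. The theorems are deduced from them in Section \ref{sec:proofs}. The proof of the main growth estimate for the characteristics is deferred to Section \ref{sec:growth}.

\subsection{Overview}

We write $A(t)\lesssim B(t)$ if there are $C$ and $T$ such that $A(t)\leq CB(t)$ for $t\geq T$, and $A\sim B$ if also $B\lesssim A$. The constants may depend on the solution and on the parameters $\delta$ and $\eps$. They never depend on the point or the particle at which an estimate is evaluated.

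\textbf{Symmetry assumption.} Except in Theorem \ref{T3}, we assume
\begin{equation}
\tag{S}\label{S}
0\leq f^\alpha_0\in C^1_c(\R^6),\qquad f_0^\alpha(Ox,Ov)=f_0^\alpha(x,v)\quad\text{for all rotations $O$ about the $x_3$-axis.}
\end{equation}
By uniqueness, the solution has the same symmetry at all times. No condition is placed on the size of the data, on $N$, on the $q_\alpha$ and $m_\alpha$, or on $\cM$. The support of the data may meet the axis.

\subsection{Review of Previous Results}

The following results explain the context. They are not used in our proofs.

\subsubsection{Behavior under the decay assumption}

\begin{theorem}[\cite{Pan22}]
\label{old1}
Let $f^\alpha_0\in C^2_c(\R^6)$ and assume \eqref{A}. Then $t^2E(t,tz)$, $t^3\nabla_xE(t,tz)$, and $t^3\rho(t,tz)$ converge uniformly in $z$. If $E_\infty$ denotes the first limit, then
$f^\alpha(t,x+vt-e_\alpha\ln(t)E_\infty(v),v)$ converges uniformly on $\R^6$.
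\end{theorem}

\begin{theorem}[\cite{MPB}]
\label{old2}
For each integer $m\geq0$ there is a neutral solution, with compactly supported data, such that $\|E(t)\|_\infty\sim t^{-m-2}$ and $\|\rho(t)\|_\infty\sim t^{-m-3}$.
\end{theorem}

\subsubsection{A priori estimates for large data}

Illner and Rein \cite{IR} and Perthame \cite{Per} proved that $\|E(t)\|_2\lesssim t^{-1/2}$ and $\|\rho(t)\|_{5/3}\lesssim t^{-3/5}$. The pointwise rate recorded in \cite{MPB} is $\|E(t)\|_\infty\lesssim t^{-1/6}$. For a single species, Wang \cite{Wang} has recently shown that the velocities remain bounded and that $|v-x/(1+t)|\lesssim(\ln t)^{-3/2}$ on the support. Schaeffer \cite{Sch22} used the Illner-Rein estimates to obtain further partial results in spherical symmetry. None of these bounds implies scattering.

\subsection{Notation}

For $z\in\R^3$ let $z_\perp=(z_1,z_2)$, and for $\delta>0$ let
$$\Omega_\delta=\{z\in\R^3:|z_\perp|\geq\delta\}.$$
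A \emph{particle} of species $\alpha$ is a solution of $\dot X=V$, $\dot V=e_\alpha E(t,X)$ that starts in $\operatorname{supp}f^\alpha_0$. The phrase ``almost every particle'' refers to the measures $f_0^\alpha\,dx\,dv$. Given limits $f^\alpha_\infty$, we set
$$F^\alpha_\infty(v)=\int f_\infty^\alpha(x,v)\,dx,\qquad\rho_\infty=\sum_{\alpha=1}^Nq_\alpha F_\infty^\alpha.$$

\subsection{Main Results}

The first theorem gives the conclusions of Theorem \ref{old1} away from the axis, with no hypothesis on the field.

\begin{theorem}
\label{T1}
Assume \eqref{S}. There are a vector field $E_\infty$, of class $C^1$ off the axis, and bounded functions $f^\alpha_\infty\geq0$ such that the following hold for all $\delta,\eps>0$ and every $\alpha$.
\begin{enumerate}[(a)]
\item The field and the densities decay at the dispersive rates:
$$\sup_{|x_\perp|\geq\delta t}\Big(t^2|E(t,x)|+t^3|\nabla_xE(t,x)|+t^3\rho^\alpha(t,x)\Big)\lesssim1.$$
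\item They have self-similar profiles:
\begin{align*}
\sup_{|x_\perp|\geq\delta t}\left|t^2E(t,x)-E_\infty\left(\frac xt\right)\right|&\lesssim t^{-1/2},\\
\sup_{|x_\perp|\geq\delta t}\left(\left|t^3\nabla_xE(t,x)-\nabla E_\infty\left(\frac xt\right)\right|+\left|t^3\rho^\alpha(t,x)-F^\alpha_\infty\left(\frac xt\right)\right|\right)&\lesssim t^{-1/2+\eps}.
\end{align*}
\item The restriction of $f^\alpha_\infty$ to $\R^3\times\Omega_\delta$ is H\"older continuous with compact support, and
$$\sup_{x\in\R^3,\ |v_\perp|\geq\delta}\big|f^\alpha\big(t,x+vt-e_\alpha\ln(t)E_\infty(v),v\big)-f^\alpha_\infty(x,v)\big|\lesssim t^{-1/2+\eps}.$$
\end{enumerate}
\end{theorem}

The second theorem shows that this description accounts for the entire plasma. In the language of scattering theory, it is a statement of asymptotic completeness.

\begin{theorem}
\label{T2}
Assume \eqref{S}, and let $E_\infty$ and $f_\infty^\alpha$ be as in Theorem \ref{T1}.
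\begin{enumerate}[(a)]
\item For almost every particle there are $X^\infty,V^\infty\in\R^3$, with $V^\infty_\perp\neq0$, such that
$$X(t)=tV^\infty-e_\alpha\ln(t)E_\infty(V^\infty)+X^\infty+O(t^{-1/2}).$$
\item For every $1\leq p<\infty$,
$$f^\alpha\big(t,x+vt-e_\alpha\ln(t)E_\infty(v),v\big)\to f^\alpha_\infty(x,v)\quad\text{in }L^p(\R^6),$$
and $t^3\rho^\alpha(t,t\,\cdot)\to F^\alpha_\infty$ in $L^1(\R^3)$.
\item We have $E_\infty=\Gamma*\rho_\infty\in L^2(\R^3)$. Particle number and energy are preserved in the limit:
$$\iint f^\alpha_\infty=\iint f^\alpha_0,\qquad
\sum_\alpha m_\alpha\iint|v|^2f^\alpha_\infty=\sum_\alpha m_\alpha\iint|v|^2f^\alpha_0+\int|E(0,x)|^2\,dx.$$
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{C}
Assume \eqref{S}.
\begin{enumerate}[(a)]
\item If the data are spherically symmetric, then Theorem \ref{T1} holds with $|x|$ and $|v|$ in place of $|x_\perp|$ and $|v_\perp|$.
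\item If no particle satisfies $V_\perp(t)\to0$, then \eqref{A} holds with $p=2$.
\item If $x_1v_2-x_2v_1\neq0$ on the support of every $f_0^\alpha$, and $t^{3/2}\|E(t)\|_\infty\to0$, then \eqref{A} holds with $p=2$.
\end{enumerate}
\end{corollary}

\begin{remark}
If $\cM\neq0$, then $\int\rho_\infty=\cM$ by Theorem \ref{T2}. Hence $\rho_\infty$ and $E_\infty$ do not vanish identically, and the rates in Theorem \ref{T1}(a) are attained for small $\delta$. As far as we know, Theorems \ref{T1} and \ref{T2} are the first scattering results for \eqref{VP} that hold for data of arbitrary size with charges of both signs. They also appear to be the first beyond spherical symmetry, even when $N=1$.
\end{remark}

\begin{remark}
We do not prove \eqref{A}. Our results require symmetry, and they give no pointwise decay rate near the axis. By Corollary \ref{C}(b), an axisymmetric solution can violate \eqref{A} only through particles whose transverse velocity tends to zero. By Theorem \ref{T2}(a), these particles carry no mass. Corollary \ref{C}(c) lowers the threshold $5/3$ to $3/2$ for rotating plasmas, which addresses a question raised in \cite{MPB}.
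\end{remark}

Our last result is more elementary and is independent of the others. The rates in Theorem \ref{old2} are presented in \cite{MPB} as filling the range between dispersion and the exponential decay known on the torus. The exponential rate is itself attained in the whole space if the data are allowed to have tails.

\begin{theorem}
\label{T3}
Suppose $q_1>0>q_2$. Let $\lambda$ be a positive Schwartz function on $\R$ such that $t^3\lambda(t)$ is nonincreasing for large $t$. Then \eqref{VP} has a neutral $C^1$ solution on $[0,\infty)$, with nonnegative and rapidly decreasing data, such that
$$\|E(t)\|_\infty\sim\lambda(t)\qquad\text{and}\qquad\|\rho(t)\|_\infty\sim\lambda(t).$$
In particular, the rate $e^{-\gamma t}$ occurs for every $\gamma>0$.
\end{theorem}

\subsection{Strategy of the Proof}

The scaling $f^\alpha\mapsto f^\alpha(\Lambda t,\Lambda^{1/3}x,\Lambda^{-2/3}v)$ preserves \eqref{VP}, the norms $\|f^\alpha\|_\infty$, and $\sup_tt^{5/3}\|E(t)\|_\infty$. Thus the exponent in \eqref{A} is the critical one, and the estimates of \cite{IR,Per} are supercritical. Our main observation is that they become exactly critical away from an axis of symmetry. Conservation of angular momentum confines one component of $x-vt$, so the problem is two-dimensional there in both position and velocity.

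The proof has four steps.
\begin{enumerate}
\item Transverse velocities converge uniformly. Hence no particle can travel from the axis into the region $|x_\perp|\geq\delta t$ at a late time. Here we combine the decay estimates of \cite{IR,Per} with an argument from Horst's proof of global existence in axisymmetry \cite{Horst82}.
\item In that region, the dissipation in the Illner-Rein identity controls the total variation in time of the rescaled field energy density. Hence this energy cannot concentrate.
\item Nonconcentration supplies the small constant in a critical Gronwall inequality, which gives $|x-vt|\lesssim t^\eps$. From then on the problem is subcritical, and we use localized forms of arguments from \cite{BD,IPWW,Pan22}.
\item A particle with nonzero angular momentum can approach the axis only at an infinite cost in dissipation. Hence almost every particle stays away from it.
\end{enumerate}
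The second step is modeled on Ladyzhenskaya's treatment of the two-dimensional Navier-Stokes equations \cite{Lad}. The outcome parallels the regularity of axisymmetric Navier-Stokes flows off the axis \cite{CKN}. Theorem \ref{T3} is proved by solving from $t=\infty$, as Caglioti and Maffei \cite{CM} did on the circle.

\section{Preliminary Lemmas}
\label{sec:lemmas}

Throughout this section we assume \eqref{S}.

\subsection{Further Notation and Preliminary Estimates}

For $t\geq1$ we use the variables $z=x/t$ and $y=x-vt$. This change of variables preserves Lebesgue measure on $\R^6$. Define
$$h^\alpha(t,z,y)=f^\alpha\left(t,tz,z-\frac yt\right),\qquad\cE(t,z)=t^2E(t,tz),\qquad\sigma^\alpha(t,z)=\int h^\alpha\,dy=t^3\rho^\alpha(t,tz),$$
and
$$\sigma=\sum_\alpha q_\alpha\sigma^\alpha,\qquad n=\sum_\alpha\sigma^\alpha,\qquad J=\sum_\alpha q_\alpha\int y\,h^\alpha\,dy,\qquad k=\sum_\alpha\int|y|^2h^\alpha\,dy.$$
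Then $\cE=\Gamma*\sigma$, the norms $\|n(t)\|_1$ and $\|h^\alpha(t)\|_\infty$ are constant, and
\begin{equation}
\label{h}
\partial_th^\alpha-\frac{y}{t^2}\cdot\nabla_zh^\alpha-\frac{e_\alpha}{t}\,\cE\cdot\nabla_yh^\alpha=0,\qquad\partial_t\sigma=\frac1{t^2}\nabla\cdot J.
\end{equation}
Along a characteristic we write $Z=X/t$ and $Y=X-tV$, so that
\begin{equation}
\label{char}
\dot Z=-\frac Y{t^2},\qquad\dot Y=-\frac{e_\alpha}t\,\cE(t,Z),\qquad V=Z-\frac Yt.
\end{equation}
Finally, let
$$K(t)=\frac12\sum_\alpha m_\alpha\iint|y|^2h^\alpha\,dy\,dz.$$

The first lemma is the identity of \cite{IR,Per}; see also \cite{DR}. We include its proof to show that the signs of the charges play no role.

\begin{lemma}
\label{Lenergy}
For $t\geq1$ we have $K(t)\leq Ct$, $\|\cE(t)\|_2\leq C$, and $\|J(t)\|_1\leq CK(t)^{1/2}$. Moreover,
$$\int_1^\infty\frac{K(t)}{t^2}\,dt<\infty.$$
\end{lemma}

\begin{proof}
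Write $\cE=-\nabla\Phi$ with $\Phi=(4\pi|z|)^{-1}*\sigma$, and let $U=\frac12\int|\cE|^2=\frac12\int\Phi\sigma$. By \eqref{h},
$$\dot K=-\frac1t\int\cE\cdot J\,dz,\qquad\dot U=\int\Phi\,\partial_t\sigma\,dz=\frac1{t^2}\int\cE\cdot J\,dz.$$
Thus $\frac d{dt}(K/t+U)=-K/t^2$, and both $K$ and $U$ are nonnegative. The bound on $J$ follows from the Cauchy-Schwarz inequality.
\end{proof}

Since the potential is invariant under rotations about the axis, the angular momentum
\begin{equation}
\label{ell}
\ell=X_1V_2-X_2V_1=Z_2Y_1-Z_1Y_2
\end{equation}
is constant along characteristics. Hence $|\ell|\leq L$ for all particles and some constant $L$.

\begin{lemma}
\label{Lslab}
Let $r=|z_\perp|>0$ and $t\geq1$. If $h^\alpha(t,z,y)=0$ for all $\alpha$ and all $|y|>P$, then $n(t,z)\leq CP^2/r$. Furthermore,
$$\int|z_\perp|\,n^2\,dz+\int|z_\perp|^{1/3}|J|^{4/3}\,dz\leq CK(t).$$
\end{lemma}

\begin{proof}
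By \eqref{ell}, the function $h^\alpha(t,z,\cdot)$ is supported in a slab of width $2L/r$. The part of this slab inside the ball $|y|\leq P$ has measure at most $2\pi LP^2/r$, which gives the first claim. In general we obtain $n\leq CP^2/r+k/P^2$ for every $P>0$. Optimizing in $P$ yields $n\leq C(k/r)^{1/2}$. Consequently $|J|\leq C(nk)^{1/2}\leq Ck^{3/4}r^{-1/4}$. It remains to use $\int k\,dz\leq CK$.
\end{proof}

We also need three local facts from potential theory. Let $\omega(s)=s(1+\ln^+(1/s))$, which is an increasing function of $s>0$.

\begin{lemma}
\label{Lpot}
Let $\phi\in C^1_c(\R^3)$, $F=\Gamma*\phi$, and $B=B_R(z)$.
\begin{enumerate}[(a)]
\item $\displaystyle|F(z)|\leq\frac1{|B|}\int_B|F|+CR\|\phi\|_{L^\infty(B)}$, where $C$ is an absolute constant.
\item If $M=\|\phi\|_{L^\infty(B)}+\|\phi\|_1$ and $|z'-z|\leq R/2$, then $|F(z)|\leq C_RM$ and $|F(z')-F(z)|\leq C_RM\omega(|z'-z|)$.
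\item For $0<\beta<1$, we have $|\nabla F(z)|\leq C_{R,\beta}\big(\|F\|_{L^\infty(B)}+\|\phi\|_{C^\beta(B)}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F=\Gamma*(\phi\mathbf 1_B)+F_0$. The first term is bounded everywhere by $CR\|\phi\|_{L^\infty(B)}$, and $F_0$ is harmonic in $B$. The mean value property of $F_0$ gives (a). The first term satisfies the classical log-Lipschitz estimate, while $F_0$ and $\nabla F_0$ are bounded by $C_R\|\phi\|_1$ on $B_{R/2}(z)$. This gives (b). Part (c) is the interior Schauder estimate \cite[Chapter 4]{GT}, applied to the potential of $F$ that vanishes at $z$.
\end{proof}

\subsection{Preliminary Bounds on the Field and the Characteristics}

\begin{lemma}
\label{Ltrans}
For $t\geq2$ and $z_\perp\neq0$,
\begin{equation}
\label{rough}
|\cE(t,z)|\leq\frac{C(t\ln t)^{1/2}}{|z_\perp|}.
\end{equation}
For every particle the limit $V_\perp^\infty=\lim_{t\to\infty}V_\perp(t)$ exists, and
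\begin{equation}
\label{trans}
|V_\perp(t)-V_\perp^\infty|+|Z_\perp(t)-V_\perp^\infty|\lesssim t^{-1/5}.
\end{equation}
\end{lemma}

\begin{proof}
Let $R_0$ bound $|x|$ on the supports of the data, and put
$$Q(t)=2+R_0+t+\sup|V(s)|,$$
where the supremum is over all particles and all $s\in[0,t]$. At a time $t\geq1$, every particle has $|X|\leq Q^2$, $|Z|\leq2Q$, and $|Y|\leq2Q^2$. Lemma \ref{Lslab} gives $|z_\perp|\,n\leq CQ^4$.

Let $z$ and $z'$ have cylindrical coordinates $(r,0,z_3)$ and $(r',\vartheta,z_3')$. Set
$$d_\pm=\big((r\pm r')^2+(z_3-z_3')^2\big)^{1/2}.$$
Then $\int_0^{2\pi}|z-z'|^{-2}d\vartheta=2\pi/(d_-d_+)$ and $d_+\geq r$. Since $n$ is axisymmetric,
$$|\cE(t,z)|\leq\frac Cr\iint\frac{r'\,n(t,r',z_3')}{d_-}\,dr'\,dz_3'.$$
The region $d_-\leq Q^{-4}$ contributes at most $C$ to the integral. On the remaining region we use the Cauchy-Schwarz inequality. By Lemmas \ref{Lenergy} and \ref{Lslab} we have $\iint(r'n)^2\,dr'dz_3'\leq Ct$. The integral of $d_-^{-2}$ over $\{d_-\geq Q^{-4},\ |z'|\leq2Q\}$ is at most $C\ln Q$. Therefore
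\begin{equation}
\label{roughQ}
|\cE(t,z)|\leq\frac{C(t\ln Q)^{1/2}}{|z_\perp|},\qquad\text{that is,}\qquad|E(t,x)|\leq\frac{C(\ln Q)^{1/2}}{t^{1/2}|x_\perp|}.
\end{equation}
In addition, $\|E\|_\infty\leq C\|\rho\|_1^{1/3}\|\rho\|_\infty^{2/3}\leq CQ^2$.

Now let $1\leq t\leq t'\leq2t$, write $Q=Q(t')$, and fix $i\in\{1,2\}$. On $[t,t']$ every particle satisfies $|X_i|\leq Q^2$ and $|\ddot X_i|\leq\kappa(X_i)$, where
$$\kappa(\xi)=C\min\left\{Q^2,\frac{(\ln Q)^{1/2}}{t^{1/2}|\xi|}\right\}.$$
Splitting the integral at $|\xi|=Q^{-3}$ and using $Q\geq t$, we find
$$I:=\int_{|\xi|\leq Q^2}\kappa(\xi)\,d\xi\leq Ct^{-1/2}(\ln Q)^{3/2}.$$
On a subinterval where $V_i$ does not change sign, $X_i$ is monotone, so $V_i^2$ changes by at most $2I$. If $V_i$ has no zero in $[t,t']$, this gives $|V_i(t')-V_i(t)|\leq\sqrt{2I}$. Otherwise, using the first and last zeros, both $|V_i(t)|$ and $|V_i(t')|$ are at most $\sqrt{2I}$. In either case
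\begin{equation}
\label{dyadic}
|V_\perp(t')-V_\perp(t)|\leq Ct^{-1/4}(\ln Q(t'))^{3/4}.
\end{equation}

Summing \eqref{dyadic} over dyadic intervals shows that $|V_\perp(s)|\leq C(\ln Q(t))^{3/4}$ for $s\leq t$. Hence $\|\rho(s)\|_\infty\leq CQ(t)(\ln Q(t))^{3/2}$ and $\|E(s)\|_\infty\leq CQ(t)^{3/4}$. It follows that $Q(t)\leq CtQ(t)^{3/4}$ for $t\geq1$, so $Q(t)\leq Ct^4$.

Inserting this bound into \eqref{roughQ} proves \eqref{rough}. Inserting it into \eqref{dyadic} and summing proves the estimate of $V_\perp$ in \eqref{trans}. The estimate of $Z_\perp$ follows from $Z(t)=t^{-1}X(0)+t^{-1}\int_0^tV(s)\,ds$.
\end{proof}

For each particle let $b=|V_\perp^\infty|$, and let $\cP_\delta$ denote the set of particles, of all species, with $b\geq\delta$. By \eqref{trans}, there is $T_\delta$ such that for $t\geq T_\delta$:
\begin{equation}
\label{sep}
\begin{gathered}
\text{every particle in $\cP_\delta$ has $Z(t),V(t)\in\Omega_{\delta/2}$;}\\
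\text{every particle with $Z(t)\in\Omega_\delta$ or $V(t)\in\Omega_\delta$ belongs to $\cP_{\delta/2}$.}
\end{gathered}
\end{equation}
All estimates below are proved for every $\delta>0$. We can therefore use \eqref{sep} to pass freely between the families $\cP_\delta$ and $\Omega_\delta$.

On $\cP_\delta$, \eqref{char} and \eqref{rough} give $|\dot Y|\lesssim t^{-1/2}(\ln t)^{1/2}$. Hence $Z(t)$ and $V(t)$ have a common limit $V^\infty\in\Omega_\delta$, and
\begin{equation}
\label{first}
|Y(t)|\lesssim t^{3/5},\qquad|Z(t)-V^\infty|\lesssim t^{-2/5},\qquad|Z(t)|\lesssim1\qquad\text{on }\cP_\delta.
\end{equation}

\subsection{Nonconcentration of the Field Energy}

The next lemma is where the critical character of the problem appears.

\begin{lemma}
\label{Ldom}
The function $H(z)=\sup_{t\geq1}|\cE(t,z)|^2$ is integrable on every compact set $S$ that does not meet the axis.
\end{lemma}

\begin{proof}
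Choose an axisymmetric function $\chi\in C_c^\infty(\R^3)$ with $0\leq\chi\leq1$, supported off the axis and equal to one near $S$. Let $u=\chi\cE$. Since $\nabla\cdot\cE=\sigma$ and $\nabla\times\cE=0$, Lemmas \ref{Lenergy} and \ref{Lslab} give
$$\|u\|_2\leq C,\qquad\|\nabla u\|_2^2=\|\nabla\cdot u\|_2^2+\|\nabla\times u\|_2^2\leq C(1+K).$$
The scalar $|u|$ is a Lipschitz function of $(r,z_3)$ alone. On its support, the measures $r\,dr\,dz_3$ and $dr\,dz_3$ are comparable. We may therefore apply Ladyzhenskaya's inequality $\|w\|_4^4\leq C\|w\|_2^2\|\nabla w\|_2^2$ in the plane, which yields
$$\|\cE(t)\|_{L^4(S)}\leq C(1+K)^{1/4}.$$

By \eqref{h} we have $\partial_t\cE=t^{-2}\,\Gamma*(\nabla\cdot J)$. Split $J=\chi J+(1-\chi)J$. For the first part we use the Calder\'on-Zygmund inequality in $L^{4/3}(\R^3)$. The second part is supported at a positive distance from $S$, where $\nabla\Gamma$ is bounded. By Lemmas \ref{Lenergy} and \ref{Lslab},
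$$\|\partial_t\cE(t)\|_{L^{4/3}(S)}\leq Ct^{-2}\big(\|\chi J\|_{4/3}+\|J\|_1\big)\leq Ct^{-2}(1+K)^{3/4}.$$
H\"older's inequality and Lemma \ref{Lenergy} now give
$$\int_1^\infty\!\!\int_S\big|\partial_t|\cE|^2\big|\,dz\,dt\leq C\int_1^\infty\frac{1+K(t)}{t^2}\,dt<\infty.$$
The claim follows from $H(z)\leq|\cE(1,z)|^2+\int_1^\infty\big|\partial_t|\cE(t,z)|^2\big|\,dt$.
\end{proof}

With this lemma, the exponent $3/5$ in \eqref{first} can be made arbitrarily small.

\begin{lemma}
\label{Lgrowth}
For all $\delta,\eps>0$, we have $|Y(t)|\lesssim t^\eps$ on $\cP_\delta$.
\end{lemma}

\begin{proof}
See Section \ref{sec:growth}.
\end{proof}

\subsection{Improved Bounds on the Particle Density and the Field}

\begin{lemma}
\label{Lsharp}
For every $\delta>0$ and all $z,z'\in\Omega_\delta$,
$$n(t,z)+|\cE(t,z)|\lesssim1,\qquad|\cE(t,z)-\cE(t,z')|\lesssim\omega(|z-z'|).$$
Moreover, $|Y(t)|\lesssim\ln t$ on $\cP_\delta$.
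\end{lemma}

\begin{proof}
We apply Lemma \ref{Lgrowth} with $\eps=1/10$. By Lemma \ref{Lslab} and \eqref{sep}, we have $n\lesssim t^{1/5}$ on every $\Omega_\delta$. Lemma \ref{Lpot}(b) then gives
$$|\cE(t,z)-\cE(t,z')|\lesssim t^{1/5}|z-z'|^{1/2}\qquad\text{for }z,z'\in\Omega_\delta.$$
Here the bound on $|\cE|$ is used when $z$ and $z'$ are far apart.

Consider two particles of the same species with $Z_1(t)=Z_2(t)\in\Omega_\delta$ at a large time $t$. Both belong to $\cP_{\delta/2}$. For a fixed large $T$ and all $s\in[T,t]$, they lie in $\Omega_{\delta/4}$ and satisfy
$$|Z_1(s)-Z_2(s)|\leq\int_s^t\frac{|Y_1|+|Y_2|}{\tau^2}\,d\tau\leq Cs^{-9/10}.$$
Consequently
$$|\dot Y_1(s)-\dot Y_2(s)|\leq Cs^{-1+1/5-9/20}=Cs^{-5/4}.$$
The support of the solution at time $T$ is compact, so $|Y_1(t)-Y_2(t)|\leq C$. Thus the support of $h^\alpha(t,z,\cdot)$ has bounded diameter, and $n\lesssim1$ on $\Omega_\delta$.

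Since $\delta$ is arbitrary, Lemma \ref{Lpot}(b) gives the estimates of $\cE$. The bound on $Y$ then follows from \eqref{char}.
\end{proof}

\begin{lemma}
\label{Lfield}
There is a vector field $E_\infty$, defined off the axis, such that for every $\delta>0$
$$\sup_{z\in\Omega_\delta}|\cE(t,z)-E_\infty(z)|\lesssim t^{-1/2}.$$
On $\Omega_\delta$ it is bounded and satisfies $|E_\infty(z)-E_\infty(z')|\leq C\omega(|z-z'|)$.
\end{lemma}

\begin{proof}
Let $t$ be large, put $R=1/t$, and define $\Gamma_R(\xi)=\frac1{4\pi}\xi(|\xi|^2+R^2)^{-3/2}$. Then
$$|\Gamma-\Gamma_R|\leq C\min\{|\xi|^{-2},R^2|\xi|^{-4}\},\qquad|\nabla\Gamma_R|\leq C(|\xi|+R)^{-3}.$$
Let $z\in\Omega_\delta$ and $s\in[t,2t]$. On $B_{\delta/2}(z)$, Lemma \ref{Lsharp} gives $|\sigma(s)|\leq C$ and $|J(s)|\leq C\ln t$. Globally we have $\|\sigma(s)\|_1\leq C$ and $\|J(s)\|_1\leq Ct^{1/2}$. Splitting each convolution at $|\xi|=\delta/2$ and using \eqref{h}, we obtain
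$$|\cE(s,z)-\Gamma_R*\sigma(s,z)|\leq CR,\qquad|\partial_s(\Gamma_R*\sigma)(s,z)|\leq Ct^{-2}\big(\ln^2t+t^{1/2}\big).$$
Hence $|\cE(s,z)-\cE(t,z)|\leq Ct^{-1/2}$. Summing over dyadic intervals proves the convergence. The last statement follows from Lemma \ref{Lsharp}.
\end{proof}

\subsection{Continuity of the Rescaled Distributions}

\begin{lemma}
\label{Lholder}
Let $\delta>0$ and $0<\eps<1/2$. For $z_1,z_2\in\Omega_\delta$ and $y_1,y_2\in\R^3$,
$$|h^\alpha(t,z_1,y_1)-h^\alpha(t,z_2,y_2)|\lesssim t^\eps D^{1-\eps},\qquad D=|z_1-z_2|+|y_1-y_2|.$$
\end{lemma}

\begin{proof}
Since $h^\alpha$ is bounded, we may assume $0<D<t^{-\eps}$. We may also assume $h^\alpha(t,z_1,y_1)\neq0$. Put $\Lambda=\ln(1/D)$, so that $\Lambda\geq\eps\ln t\geq1$ for large $t$.

Let $(Z_i,Y_i)$ be the characteristic through $(z_i,y_i)$ at time $t$. The first is a particle in $\cP_{\delta/2}$. By \eqref{sep} and Lemma \ref{Lsharp}, there are $T_1$ and $C_0$ such that, for $s\geq T_1$, we have $Z_1(s)\in\Omega_{\delta/4}$ and
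$$|e_\alpha|\,|\cE(s,z)-\cE(s,z')|\leq C_0\Lambda\,(|z-z'|+D)\qquad\text{for }z,z'\in\Omega_{\delta/8}.$$
Fix $T=\max\{T_1,2C_0/\eps\}$, and for $s\in[T,t]$ define
$$\zeta(s)=|Z_1(s)-Z_2(s)|,\qquad\upsilon(s)=\max_{\tau\in[s,t]}|Y_1(\tau)-Y_2(\tau)|.$$
By \eqref{char}, $\zeta(s)\leq D+\upsilon(s)/s$. As long as $\zeta\leq\delta/8$ on $[s,t]$, we also have
$$\upsilon(s)\leq D+C_0\Lambda\int_s^t\left(\frac{2D}\tau+\frac{\upsilon(\tau)}{\tau^2}\right)d\tau.$$
Gronwall's inequality and $\ln t\leq\Lambda/\eps$ then give
$$\upsilon(s)\leq D(1+2C_0\Lambda\ln t)\,e^{C_0\Lambda/T}\leq C\Lambda^2D^{1-\eps/2}\leq CD^{1-\eps}.$$
Thus $\zeta(s)\leq CD^{1-\eps}$, which is less than $\delta/16$ when $t$ is large. By continuity these bounds hold down to $s=T$. The result follows because $h^\alpha$ is constant along characteristics and $h^\alpha(T)\in C_c^1(\R^6)$.
\end{proof}

\section{Proofs of Theorems}
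\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{T1}]
Lemmas \ref{Lsharp} and \ref{Lfield} contain the bounds on $E$ and $\rho^\alpha$ in (a) and the first estimate in (b). We prove the remaining claims in four steps. Since $\eps$ is arbitrary, we replace fixed multiples of $\eps$ by $\eps$ at the end of each step.

\medskip
\emph{\underline{Step 1:} Convergence of the modified characteristics}

On $\cP_\delta$, Lemma \ref{Lsharp} gives $|V-V^\infty|\lesssim t^{-1}$ and $|Z-V^\infty|\lesssim t^{-1}\ln t$. By Lemma \ref{Lfield},
\begin{equation}
\label{along}
|\cE(t,Z(t))-E_\infty(V^\infty)|\lesssim t^{-1/2}.
\end{equation}
Hence $Y+e_\alpha\ln(t)E_\infty(V^\infty)$ has derivative $O(t^{-3/2})$. Also $\ln(t)|E_\infty(V)-E_\infty(V^\infty)|\lesssim t^{-1}\ln^2t$. Therefore
$$\cW(t)=Y(t)+e_\alpha\ln(t)E_\infty(V(t))$$
has a limit $\cW^\infty$, and
\begin{equation}
\label{W}
|\cW(t)-\cW^\infty|+|V(t)-V^\infty|\lesssim t^{-1/2},\qquad|\cW(t)|+|V(t)|\lesssim1\qquad\text{on }\cP_\delta.
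\end{equation}

\medskip
\emph{\underline{Step 2:} Convergence of the distribution functions}

For $v$ off the axis, define
\begin{equation}
\label{G}
G^\alpha(t,w,v)=f^\alpha(t,y+vt,v)=h^\alpha\left(t,v+\frac yt,y\right),\qquad y=w-e_\alpha\ln(t)E_\infty(v).
\end{equation}
Then $G^\alpha(t,\cW(t),V(t))$ is constant along each particle in $\cP_\delta$ for large $t$. By \eqref{sep} and \eqref{W}, the restriction of $G^\alpha(t)$ to $\R^3\times\Omega_\delta$ is supported in a ball independent of $t$, for large $t$.

Let $\xi,\xi'\in\R^3\times\Omega_\delta$ with $|\xi-\xi'|\leq1$, and suppose that $G^\alpha(t)$ is nonzero at one of them. The two values of $y$ in \eqref{G} are then $O(\ln t)$, and they differ by at most $C\ln(t)\,\omega(|\xi-\xi'|)$. The two values of $v+y/t$ lie in $\Omega_{\delta/2}$. Lemma \ref{Lholder} yields, for every $\eps>0$,
\begin{equation}
\label{Gholder}
|G^\alpha(t,\xi)-G^\alpha(t,\xi')|\lesssim t^\eps|\xi-\xi'|^{1-\eps}.
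\end{equation}

Now let $t/2\leq t'\leq2t$ and $\xi\in\R^3\times\Omega_\delta$, with $G^\alpha(t,\xi)\neq0$. Then $\xi=(\cW(t),V(t))$ for a particle in $\cP_{\delta/2}$. Put $\xi'=(\cW(t'),V(t'))$. We have $|\xi'-\xi|\lesssim t^{-1/2}$ by \eqref{W}. Applying \eqref{Gholder} with $\delta/4$ in place of $\delta$ gives
$$|G^\alpha(t,\xi)-G^\alpha(t',\xi)|=|G^\alpha(t',\xi')-G^\alpha(t',\xi)|\lesssim t^{-1/2+2\eps}.$$
The roles of $t$ and $t'$ can be exchanged, so this estimate holds for all $\xi\in\R^3\times\Omega_\delta$. Summing over dyadic intervals produces a limit $f^\alpha_\infty$ with the rate stated in (c).

The limit satisf$ $ies $0\leq f_\infty^\alpha\leq\|f_0^\alpha\|_\infty$, and we set it to zero where $v_\perp=0$. Combining the convergence rate with \eqref{Gholder} at $t=|\xi-\xi'|^{-2}$ shows that it is H\"older continuous on $\R^3\times\Omega_\delta$. This proves (c).

\medskip
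\emph{\underline{Step 3:} Convergence of the densities}

Let $z\in\Omega_\delta$. By \eqref{G},
$$\sigma^\alpha(t,z)-\int G^\alpha(t,w,z)\,dw=\int\left[h^\alpha(t,z,y)-h^\alpha\left(t,z+\frac yt,y\right)\right]dy.$$
Where the integrand is nonzero, there is a particle with $Y(t)=y$ and with either $Z(t)=z$ or $V(t)=z$. Hence $|y|\lesssim\ln t$, and Lemma \ref{Lholder} bounds the right side by $Ct^{-1+3\eps}$. By Step 2, $\int G^\alpha(t,w,z)\,dw$ differs from $F_\infty^\alpha(z)$ by at most $Ct^{-1/2+\eps}$. This proves the estimate of $\rho^\alpha$ in (b).

\medskip
\emph{\underline{Step 4:} Convergence of the field gradient}

Lemma \ref{Lholder} and the bound $|Y|\lesssim\ln t$ give $\|\sigma(t)\|_{C^{1/2}(\Omega_\delta)}\lesssim t^\eps$. Let $t'\in[t,2t]$. Interpolating between this bound and Step 3, we find
$$\|\sigma(t')-\sigma(t)\|_{C^\eps(\Omega_\delta)}\lesssim\big(t^{-1/2+\eps}\big)^{1-2\eps}\big(t^{\eps}\big)^{2\eps}\leq t^{-1/2+2\eps}.$$
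Lemmas \ref{Lpot}(c) and \ref{Lfield} then yield $|\nabla\cE(t')-\nabla\cE(t)|\lesssim t^{-1/2+2\eps}$ on $\Omega_{2\delta}$. Summing over dyadic intervals shows that $E_\infty$ is $C^1$ off the axis, and it gives the remaining estimates in (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For each particle let $I=\int_1^\infty|Y(t)|^2t^{-2}\,dt$. Lemma \ref{Lenergy} and Fubini's theorem show that $I<\infty$ for almost every particle. Also $\ell\neq0$ for almost every particle, because $\{x_1v_2=x_2v_1\}$ is a null set.

Suppose that a particle with these two properties had $b=0$. Then $Z_\perp(t)\to0$ by \eqref{trans}, so
$$|Z_\perp(t)|\leq\int_t^\infty\frac{|Y(s)|}{s^2}\,ds\leq\left(\frac It\right)^{1/2}.$$
By \eqref{ell} we obtain $\ell^2\leq|Z_\perp|^2|Y|^2\leq I\,|Y|^2/t$. Thus $|Y|^2t^{-2}\geq\ell^2/(It)$, which contradicts $I<\infty$. We conclude that $b>0$ for almost every particle.

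For a particle with $b>0$, \eqref{along} gives $V(t)=V^\infty-e_\alpha t^{-1}E_\infty(V^\infty)+O(t^{-3/2})$. Since $X=tV+Y$, Step 1 above proves (a), with $X^\infty=\cW^\infty-e_\alpha E_\infty(V^\infty)$.

Let $M^\alpha=\iint f_0^\alpha$, and let $M_\delta^\alpha$ be the part of this integral carried by $\cP_\delta$. We have just shown that $M^\alpha_\delta\to M^\alpha$ as $\delta\to0$. The change of variables in \eqref{G} preserves measure, so $\iint G^\alpha(t)=M^\alpha$. By \eqref{sep}, the integral of $G^\alpha(t)$ over $\R^3\times\Omega_{\delta/2}$ is at least $M_\delta^\alpha$ for large $t$. On that set the convergence is uniform and the supports are bounded. Hence $\iint f^\alpha_\infty\geq M^\alpha_\delta$ for every $\delta$. Together with Fatou's lemma, this gives $\iint f_\infty^\alpha=M^\alpha$.

Nonnegative functions that converge almost everywhere, and whose integrals converge to the integral of the limit, converge in $L^1$. Therefore $G^\alpha(t)\to f_\infty^\alpha$ in $L^1(\R^6)$ and $\sigma^\alpha(t)\to F^\alpha_\infty$ in $L^1(\R^3)$. Convergence in $L^p$ follows from the uniform bound on $G^\alpha$. This proves (b).

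It also follows that $\cE(t)=\Gamma*\sigma(t)\to\Gamma*\rho_\infty$ in $L^1_{\rm loc}$. Thus $E_\infty=\Gamma*\rho_\infty$, and $E_\infty\in L^2$ by Lemma \ref{Lenergy} and Fatou's lemma.

It remains to consider the energy. In $L^2(f_0^\alpha\,dx\,dv)$, Lemma \ref{Lenergy} gives $\|Y(t)\|\leq Ct^{1/2}$. By \eqref{char}, $V(t)$ converges in this space. The distribution of $V(t)$ has density $\int G^\alpha(t,w,\cdot)\,dw$, which tends to $F_\infty^\alpha$ in $L^1$. Hence $\iint|v|^2f^\alpha(t)\to\iint|v|^2f^\alpha_\infty$. Since $\|E(t)\|_2^2=t^{-1}\|\cE(t)\|_2^2\to0$, conservation of energy completes the proof of (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
(a) Apply Theorem \ref{T1} to each of the three coordinate axes. A point with $|z|\geq\delta$ is at distance at least $\delta/2$ from one of them, and the limits agree wherever two of them are defined.

(b) By \eqref{trans}, $b$ is a continuous function on each of the compact sets $\operatorname{supp}f_0^\alpha$. If it never vanishes, then all particles belong to a single $\cP_\delta$. Lemma \ref{Lsharp} and \eqref{sep} give $\|\sigma(t)\|_\infty\lesssim1$. Hence $\|\cE(t)\|_\infty\lesssim1$, which is \eqref{A} with $p=2$.

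(c) The hypothesis gives $|\dot Y|=o(t^{-1/2})$, so $|Y|=o(t^{1/2})$. A particle with $b=0$ would then have $|Z_\perp|=o(t^{-1/2})$, and hence $\ell=0$ by \eqref{ell}. This is excluded, so (b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The hypothesis on $\lambda$ implies
\begin{equation}
\label{mu}
\mu(t):=\int_t^\infty(1+s)\lambda(s)\,ds\leq C(1+t)^2\lambda(t)\qquad\text{for }t\geq0.
\end{equation}

\medskip
\emph{\underline{Step 1:} The scattering data}

Choose a real Schwartz function $\psi\not\equiv0$ with $\hat\psi\in C_c^\infty(\R^3\setminus\{0\})$. Define a real Schwartz function $g(x,v)$ through its Fourier transform
$$\hat g(\xi,\eta)=\hat\psi(\xi)\,\lambda\left(\frac{\xi\cdot\eta}{|\xi|^2}\right)e^{-|\xi\times\eta|^2}.$$
The function $\int g(x-vt,v)\,dv$ has Fourier transform $\hat g(\xi,t\xi)$, so it equals $\lambda(t)\psi(x)$.

Let $g_0\geq|g|$ be a Schwartz function. One is obtained by mollifying, at unit scale, the supremum of $|g|$ over unit balls. For small $a>0$ put
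$$f^1_\infty=\frac{a(g_0+g)}{q_1},\qquad f^2_\infty=\frac{ag_0}{|q_2|},\qquad f^\alpha_\infty=0\quad(\alpha>2).$$
These functions are nonnegative, and $\sum_\alpha q_\alpha f_\infty^\alpha=ag$.

\medskip
\emph{\underline{Step 2:} The characteristics}

Let $\mathcal X$ be the set of continuous fields $E$ on $[0,\infty)\times\R^3$ for which $\|E(t)\|_\infty$ and the Lipschitz constant of $E(t)$ are at most $\lambda(t)$. It is complete for the norm $\|E\|=\sup_t\|E(t)\|_\infty/\lambda(t)$.

Given $E\in\mathcal X$, let $X(s)$ be the characteristic of species $\alpha$ through $(x,v)$ at time $t$. Put $\pi=(x-vt,v)$ and
$$B^\alpha(t,x,v)=e_\alpha\int_t^\infty\big(-sE(s,X(s)),\,E(s,X(s))\big)\,ds,\qquad f^\alpha(t,x,v)=f_\infty^\alpha(\pi+B^\alpha).$$
Since $\pi+B^\alpha=\lim_{s\to\infty}(X-sV,V)(s)$, the function $f^\alpha$ is constant along characteristics. Let $\rho[E]$ be the resulting charge density, and let $\cT E=\Gamma*\rho[E]$. In particular, $\rho[0]=a\lambda\psi$.

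Clearly $|B^\alpha|\leq C\mu(t)$. Compare $(E,x)$ with another pair $(E',x')$, keeping $t$ and $v$ fixed, and let $D=|x-x'|+\|E-E'\|$. Gronwall's inequality applied to $|X-X'|/(1+s)$ gives $|X(s)-X'(s)|\leq CD(1+s)$. Hence $|V(s)-V'(s)|\leq CD\mu(t)$, and therefore $|X(s)-X'(s)|\leq CD(1+s\mu(t))$. Because $(1+s)^2\lambda(s)$ is integrable, we conclude that
$$|B^\alpha-B'^\alpha|\leq CD\mu(t).$$

\medskip
\emph{\underline{Step 3:} The fixed point}

The first two derivatives of $f_\infty^\alpha$ are bounded by $Ca(1+|\pi|)^{-8}$ at all points within a bounded distance of $\pi$. The integral of $(1+|\pi|)^{-8}$ in $v$ is at most $C(1+t)^{-3}$, and its integral in $(x,v)$ is at most $C$. Step 2 thus gives
\begin{equation}
\label{contr}
\begin{aligned}
(1+t)^3\|\rho[E]-\rho[E']\|_\infty+\|\rho[E]-\rho[E']\|_1&\leq Ca\mu(t)\|E-E'\|,\\
(1+t)^3\|\nabla_x(\rho[E]-\rho[0])\|_\infty&\leq Ca\mu(t).
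\end{aligned}
\end{equation}
We use the standard bounds
\begin{align*}
\|\Gamma*\phi\|_\infty&\leq C\big(R\|\phi\|_\infty+R^{-2}\|\phi\|_1\big),\\
\|\nabla\Gamma*\phi\|_\infty&\leq C\big(R\|\nabla\phi\|_\infty+\|\phi\|_\infty+R^{-3}\|\phi\|_1\big)
\end{align*}
with $R=1+t$. By \eqref{mu} and \eqref{contr}, for small $a$ the map $\cT$ sends $\mathcal X$ into itself and is a contraction with constant $Ca$.

Let $E$ be its fixed point, so that $\|E\|\leq Ca$. The density $\rho[E]$ is continuous and Lipschitz in $x$, so $\nabla_xE$ is continuous. Hence the $f^\alpha$ form a $C^1$ solution of \eqref{VP}, with nonnegative and rapidly decreasing data. Taking $E'=0$ in \eqref{contr} gives
$$\|\rho(t)-a\lambda(t)\psi\|_\infty+\|E(t)-a\lambda(t)\,\Gamma*\psi\|_\infty\leq Ca^2\lambda(t).$$
For small $a$ this proves the stated rates. Finally, \eqref{contr} shows that $\|\rho(t)\|_1\to0$, so $\cM=0$. For the last assertion, take $\lambda(t)=e^{-\gamma\sqrt{1+t^2}}$.
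\end{proof}

\section{Growth of the Translated Characteristics}
\label{sec:growth}

In this section we prove Lemma \ref{Lgrowth}. The field acting on a particle depends on neighboring particles, some of which are closer to the axis. To close the estimate, we weight each particle according to its limiting distance from the axis.

\begin{proof}[Proof of Lemma \ref{Lgrowth}]
Fix $\delta\in(0,1)$. In this proof, the constants $C$ may depend on $\delta$ but not on the parameter $\eta$ introduced below.

\medskip
\emph{\underline{Step 1:} Averages of the field over small balls}

By \eqref{sep} and \eqref{first}, there is a compact axisymmetric set $S$, disjoint from the axis, that contains $B_{\delta/4}(Z(t))$ for all particles in $\cP_\delta$ and all large $t$. Let $z=Z(t)$ be such a center, and let $R\leq\delta/4$.

Rotating $B_R(z)$ about the axis sweeps out a solid torus $\mathbb T\subset S$ with $|\mathbb T|\leq CR^2$. Since $|z_\perp|\geq\delta/2$, this torus contains at least $\delta/(2R)$ disjoint rotated copies of the ball. The function $H$ of Lemma \ref{Ldom} is axisymmetric, so
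$$\int_{B_R(z)}|\cE(t)|^2\leq CR\int_{\mathbb T}H.$$
As $H\in L^1(S)$, the last integral tends to zero with $R$, uniformly in $z$. By the Cauchy-Schwarz inequality and Lemma \ref{Lpot}(a), there is a nondecreasing function $\nu$, with $\nu(R)\to0$ as $R\to0$, such that
\begin{equation}
\label{interp}
|\cE(t,z)|\leq\frac{\nu(R)}R+CR\|n(t)\|_{L^\infty(B_R(z))}.
\end{equation}

\medskip
\emph{\underline{Step 2:} A weighted bound on the force}

Let $0<\eta<\delta/4$, and choose $W_0\geq1$ with $\nu(\eta/W_0)\leq\eta^2$. Give each particle the weight
$$\theta=\min\{1,(b-\delta)_+\},$$
which does not depend on time, and define
$$W(t)=W_0+\sup\theta^3|Y(t)|.$$
The supremum is over all particles, and $W$ is finite and continuous. We claim that there is $T$ such that every particle satisfies
\begin{equation}
\label{claim}
\theta^3|\cE(t,Z(t))|\leq C\eta W(t)\qquad\text{for }t\geq T.
\end{equation}
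It suffices to consider particles with $\theta>0$, and these belong to $\cP_\delta$.

If $\theta<t^{-1/4}$, then \eqref{rough} gives
$$\theta^3|\cE(t,Z(t))|\leq Ct^{-1/4}(\ln t)^{1/2}.$$
This is at most $\eta$ for large $t$, and $W\geq1$, so \eqref{claim} holds.

Suppose instead that $\theta\geq t^{-1/4}$, and put
$$R=\frac{\eta\theta^3}{W(t)}\leq\min\left\{\frac\delta4,\frac\theta4,\frac\eta{W_0}\right\}.$$
Consider any particle, of any species, whose position $Z'(t)$ lies in $B_R(Z(t))$. Then $Z'(t)\in\Omega_{\delta/4}$, so this particle belongs to $\cP_{\delta/8}$ when $t$ is large. By \eqref{first}, each of the two particles is within
$$Ct^{-2/5}\leq\tfrac18t^{-1/4}\leq\tfrac18\theta$$
of its limit when $t$ is large. Hence $b'\geq b-\theta/2$. Since $b-\delta\geq\theta$, it follows that $\theta'\geq\theta/2$, and so $|Y'(t)|\leq8W(t)/\theta^3$.

Lemma \ref{Lslab} now gives $n\leq CW(t)^2/\theta^6$ on $B_R(Z(t))$. Also $\nu(R)\leq\eta^2$. Inserting these bounds into \eqref{interp}, we obtain
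$$|\cE(t,Z(t))|\leq\frac{\eta^2}R+CR\,\frac{W(t)^2}{\theta^6}\leq C\eta\,\frac{W(t)}{\theta^3},$$
which proves \eqref{claim}.

\medskip
\emph{\underline{Step 3:} Conclusion}

We multiply the equation for $Y$ in \eqref{char} by $\theta^3$, integrate from $T$ to $t$, and take the supremum over all particles. By \eqref{claim},
$$W(t)\leq W(T)+C\eta\int_T^t\frac{W(s)}s\,ds.$$
Gronwall's inequality gives $W(t)\leq W(T)(t/T)^{C\eta}$. Since $C$ does not depend on $\eta$, we may choose $\eta$ so that $C\eta\leq\eps$. On $\cP_{2\delta}$ we have $\theta\geq\delta$, and therefore $|Y(t)|\lesssim t^\eps$. As $\delta$ was arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} C. Bardos and P. Degond, Global existence for the Vlasov-Poisson equation in 3 space variables with small initial data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).

\bibitem{CKN} L. Caffarelli, R. Kohn, and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982).

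\bibitem{CM} E. Caglioti and C. Maffei, Time asymptotics for solutions of Vlasov-Poisson equation in a circle, J. Stat. Phys. 92 (1998).

\bibitem{CK} S.-H. Choi and S. Kwon, Modified scattering for the Vlasov-Poisson system, Nonlinearity 29 (2016).

\bibitem{DR} J. Dolbeault and G. Rein, Time-dependent rescalings and Lyapunov functionals for the Vlasov-Poisson and Euler-Poisson systems, and for related models of kinetic equations, fluid dynamics and quantum physics, Math. Models Methods Appl. Sci. 11 (2001).

\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader, and K. Widmayer, Scattering map for the Vlasov-Poisson system, Peking Math. J. 6 (2023).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Glassey} R. Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, 1996.

\bibitem{Horst82} E. Horst, On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation II: special cases, Math. Methods Appl. Sci. 4 (1982).

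\bibitem{Horst90} E. Horst, Symmetric plasmas and their decay, Comm. Math. Phys. 126 (1990).

\bibitem{IR} R. Illner and G. Rein, Time decay of the solutions of the Vlasov-Poisson system in the plasma physical case, Math. Methods Appl. Sci. 19 (1996).

\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang, and K. Widmayer, On the asymptotic behavior of solutions to the Vlasov-Poisson system, Int. Math. Res. Not. (2022).

\bibitem{Lad} O. A. Ladyzhenskaya, \emph{The Mathematical Theory of Viscous Incompressible Flow}, Gordon and Breach, 1969.

\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, Invent. Math. 105 (1991).

\bibitem{MPB} G. Mattingly, S. Pankavich, and J. Ben-Artzi, Arbitrary polynomial decay rates of neutral, collisionless plasmas, arXiv:2502.02678.

\bibitem{Pan21} S. Pankavich, Exact large time behavior of spherically symmetric plasmas, SIAM J. Math. Anal. 53 (2021).

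\bibitem{Pan22} S. Pankavich, Asymptotic dynamics of dispersive, collisionless plasmas, Comm. Math. Phys. 391 (2022).

\bibitem{Per} B. Perthame, Time decay, propagation of low moments and dispersive effects for kinetic equations, Comm. Partial Differential Equations 21 (1996).

\bibitem{Pfaf} K. Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, J. Differential Equations 95 (1992).

\bibitem{Sch91} J. Schaeffer, Global existence of smooth solutions to the Vlasov-Poisson system in three dimensions, Comm. Partial Differential Equations 16 (1991).

\bibitem{Sch22} J. Schaeffer, On time decay for the spherically symmetric Vlasov-Poisson system, Kinet. Relat. Models 15 (2022).

\bibitem{Wang} Z. Wang, Uniform velocity support for the repulsive Vlasov-Poisson system, arXiv:2611.30914.

\end{thebibliography}

\end{document}
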